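\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Theorem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Zp}{\overline{\mathbb Z}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\eps}{\varepsilon}

\title{On the Galois action on the Chow ring of a classifying stack}
\author{Claude}
\date{Autonomous unpublished manuscript}
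\begin{document}
\maketitle

\begin{abstract}
We study the action of $\Gal(\Qb/\Q)$ on the Chow ring of $BG$ over $\Qb$.\\
For a torus this action can be read off from the character lattice. For split reductive groups and for finite groups, the usual constructions only give classes defined over cyclotomic fields.\\
We prove that nevertheless every irreducible representation of $\Gal(\Qb/\Q)$ over $\F_p$ is a subquotient of the Chow ring of some split semisimple group, and of some finite $p$-group. In particular the absolute Galois group of $\Q$ acts faithfully on these rings, taken together. An analogous statement holds for the torsion in the Chow rings of quotients of permutation tori by split tori, over rational function fields.
\end{abstract}

\section*{Introduction}

In this paper we show that every irreducible mod $p$ Galois representation of $\Q$ occurs in the Chow ring of the classifying space of a split semisimple group. The main tool is a $p$-adic vanishing theorem for products of certain Brauer classes, which gives an obstruction to rational equivalence over $\Qb$.

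Let $G$ be an affine algebraic group over a perfect field $F$, and let $A^*_G$ be the Chow ring of $BG$, defined by B.~Totaro \cite{To1}. The natural way to approach it is through the base-change homomorphism
\[
A^*_G\longrightarrow (A^*_{G_{\overline F}})^{\Gal(\overline F/F)}.
\]
For a torus, $A^*_{G_{\overline F}}$ is the symmetric algebra on the character lattice, so the Galois action factors through the splitting field. N.~Karpenko \cite{Kar} proved that base change is then bijective for permutation tori. S.~Blinstein and A.~Merkurjev \cite{BM} described its kernel in degree $2$, and F.~Scavia \cite{Sca} showed that this kernel can be nonzero. F.~Sala \cite{Sa} expressed the kernel and the cokernel in terms of lattices for the tori with a resolution $0\to T\to Q\to P\to 0$ by special tori.

For other groups an earlier question arises: is there anything like a splitting field for the Chow ring? A split semisimple group, or a finite group, is given by combinatorial data. Chern classes and their transfers are defined over cyclotomic fields, so one might expect roots of unity to be enough. Totaro asked in \cite[Chapter 17]{To2} for a K\"unneth property which would imply that, once enough roots of unity are present, no field extension creates new classes in the Chow ring of a finite group. In \cite{To3} he found counterexamples by passing from $\Qb$ to function fields. That method does not concern algebraic extensions, and it leaves open how $\Gal(\Qb/\Q)$ acts. Our main result (Theorem \ref{main}) says that there is no restriction on the composition factors of this action.

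\begin{maintheorem}
Let $p$ be a prime and let $\rho$ be an irreducible continuous representation of $\Gal(\Qb/\Q)$ over $\F_p$. There are a split semisimple group $G$ over $\Q$ and an integer $i$ such that $\rho$ is a subquotient of $A^i_{G_{\Qb}}/p$. The same holds with a constant finite $p$-group of nilpotency class at most $2$ in place of $G$.
\end{maintheorem}

For example $\rho$ can be the $p$-torsion of an elliptic curve, when this is irreducible. There are thus characteristic classes for split semisimple groups which are not defined over any solvable extension of $\Q$, and every number field is needed to define the Chow ring of some such group (Corollary \ref{faithful}). These classes are torsion, since the Galois action on $A^*_{G_{\Qb}}\otimes\Q$ is trivial. We also find arbitrary Galois representations in the kernel of the base-change homomorphism for tori with a resolution $0\to\Gm^a\to Q\to T\to0$, where $Q$ is a permutation torus (Corollary \ref{tori}); this is in sharp contrast with the resolutions in the opposite direction treated in \cite{Sa}. Our groups depend on $\rho$, and the proof gives no bound on their size.

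In the first section we show that certain symbols in a field are ``$p$-adically small'' for a reason which can be written down with finitely many relations in $K_2$. This builds on F.~Bogomolov's principle that commuting pairs of characters come from valuations \cite{Bo}, in the form given by the theory of rigid elements \cite{AEJ}, and on its use by Bogomolov and Y.~Tschinkel \cite{BT} to induce unramified classes from finite groups. Our characters take values in arbitrary valuation rings, and then derivations appear besides valuations; compare \cite{AFV}.

In the second section we prove the vanishing theorem (Theorem \ref{vanishing}). The idea of detecting cycles over $\Qb$ by combining $p$-adic Hodge theory with Galois cohomology is due to S.~Bloch and H.~Esnault \cite{BE}, and was developed by C.~Schoen \cite{Sch}. Here the $p$-adic information comes from the relations in $K_2$ alone, and no integral model is needed.

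In the third section we construct cycles whose Galois conjugates are independent, on a compactification of a family of products of Severi--Brauer varieties. In the fourth section we transfer the result to classifying stacks.

\section{Null symbols}

Throughout the paper $p$ is a prime, $n=p^{31}$, $k=\Q(\mu_{p^\infty})$ and $\Gamma=\Gal(\Qb/k)$. We fix a compatible system of roots of unity $\zeta_m$, for $m$ a power of $p$, and use it to identify $\mu_m$ with $\Z/m$. Cohomology of schemes is \'etale. For a field $F\supseteq k$ we write $(a)\in H^1(F,\Z/m)$ and $(a,b)\in H^2(F,\Z/m)$ for the Kummer classes and their products; by the Merkurjev--Suslin theorem $H^2(F,\Z/m)=K_2(F)/m$. Note that every root of unity in $F$ is an $m$-th power.

Valuation rings may have any rank. \emph{Mixed characteristic} means characteristic $(0,p)$. For a ring $O$ and $x,y\in O^2$ we write $x\wedge y\in O$ for the determinant.

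Let $K\supseteq k$ be a field. We call a pair $f,g\in K^*$ \emph{admissible} if for every valuation ring $R$ of $K$ the following hold:
\begin{itemize}
\item[(i)] the torsor $(f)\in H^1(K,\Z/n)$ extends to an \'etale $\Z/n$-torsor $R'$ over $R$;
\item[(ii)] if $p\in R^*$, then $g\in K^{*n}R^*$.
\end{itemize}
In (i), let $\sigma$ generate $\Z/n$. By descent, the $R$-module $\{h\in R':\sigma h=\zeta_nh\}$ is generated by a unit of $R'$. Hence
\begin{equation}\label{unit}
f\in h^nK^{*n}\quad\text{with } h\in R'^*,\ h^n\in R^*.
\end{equation}
If $p$ lies in the maximal ideal $\mathfrak m$ of $R$, then $h$ is $\sigma$-invariant modulo $\mathfrak m$. So we can rescale $h$ in such a way that $h^n\in1+\mathfrak m$.

\begin{lemma}\label{key}
Let $f,g\in K^*$ be admissible, and let $O$ be a valuation ring of mixed characteristic. Let $\Phi:K^*\to O^2$ be a homomorphism such that $\Phi(a)\wedge\Phi(1-a)=0$ for all $a\neq0,1$. Then $\Phi(f)\wedge\Phi(g)\in nO$.
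\end{lemma}

\begin{proof}
Let $\kappa$ be the fraction field of $O$. We have $\Phi(-1)=0$. So if $\Phi(a)\neq0$ we can write $\Phi(1+a)=t(a)\Phi(a)$ with $t(a)\in\kappa$. Put
\[
r(a)=\frac{t(a)}{1-t(a)}\in\kappa\cup\{\infty\},\qquad U=\{a\in K^*:\Phi(a)\ne0,\ r(a)\ne0,\infty\}.
\]

\emph{First case: $\Phi(U)$ lies in a line $\ell\subset\kappa^2$ through the origin.} Let $T=\ker\Phi$ and $H=\Phi^{-1}(\ell)$. Then $-1\in T$, and $T+aT\subseteq T\cup aT$ for every $a\notin H$. Under these hypotheses \cite[Theorem 2.16]{AEJ} provides a valuation ring $(R,\mathfrak m)$ of $K$ such that $1+\mathfrak m\subseteq T$ and $[R^*H:H]\le2$. As $K^*/H$ is torsion-free, $R^*\subseteq H$. If $p\in R^*$, then $f,g\in K^{*n}H$, which gives the claim. Otherwise $f\in K^{*n}T$, and $\Phi(f)\in nO^2$.

\emph{Second case: there are $a_1,a_2\in U$ with linearly independent images.} We will show that $\Phi$ is a logarithmic derivative.

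If $\Phi(a)\ne\Phi(b)$, then $\Phi(a+b)=t\Phi(a)+(1-t)\Phi(b)$ with $t=t(a/b)$. In particular $r(b/a)=r(a/b)^{-1}$. Suppose that $\Phi(a),\Phi(b),\Phi(c)$ are not collinear. Then $a+b+c\neq0$; let $(\alpha,\beta,\gamma)$ be the barycentric coordinates of $\Phi(a+b+c)$ with respect to these three points. Adding the three elements in the various orders we get
\begin{equation}\label{ceva}
r(a/b)=\frac\alpha\beta,\qquad r(b/c)=\frac\beta\gamma,\qquad r(a/c)=\frac\alpha\gamma,\qquad r((a+b)/c)=\frac{\alpha+\beta}\gamma,
\end{equation}
where each equality holds unless the fraction is $0/0$.

Apply this to the triple $(ab,b,1)$, with $\Phi(a),\Phi(b)$ independent. If $r(a)$ and $r(b)$ are finite, then $\gamma\ne0$ and $r(ab)=r(a)r(b)$. Passing to inverses, the same formula holds if $r(a)$ and $r(b)$ are both nonzero. It follows that $a_1^ia_2^j\in U$ for all coprime $i,j>0$. So $\Phi(U)$ is not contained in a finite union of affine lines, and we may speak of a \emph{general} $c\in U$.

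For $a\in K^*$ define $\eps(a)=r(ac)/r(c)$, where $c\in U$ and $\Phi(c)\notin\kappa\Phi(a)$. If $\Phi(a)\ne0$ this equals $r(a)$. If $\Phi(a)=0$ it is still independent of $c$, because $r(ac)r(c')=r(acc')=r(ac')r(c)$ for general $c'\in U$. We have $\eps(1)=1$ and $\eps(a^{-1})=\eps(a)^{-1}$. Computing $r(ac\cdot bc')$ for general $c,c'$ shows that $\eps(ab)=\eps(a)\eps(b)$ when both factors are finite. Set
\[
R_0=\{a\in K^*:\eps(a)\ne\infty\}\cup\{0\},\qquad j(a)=\eps(a)\cdot(1,\Phi(a))\in\kappa^3,
\]
with $\eps(0)=0$ and $j(0)=0$. We claim that for $a,b\in R_0$ we have $a+b\in R_0$ and $j(a+b)=j(a)+j(b)$. We may assume $a,b\neq0$.

Suppose first that $\Phi(a)\ne\Phi(b)$, and apply \eqref{ceva} with a general $c\in U$. Since $r(a/c)$ and $r(b/c)$ are finite, $\gamma\ne0$. So $\eps(a),\eps(b),\eps(a+b)$ are obtained from $\alpha,\beta,\alpha+\beta$ by multiplying by $\eps(c)/\gamma$. Moreover $(\alpha+\beta)\Phi(a+b)=\alpha\Phi(a)+\beta\Phi(b)$, and the claim follows.

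Suppose now that $\Phi(a)=\Phi(b)$, and take again a general $c\in U$. As $r(b/c)\ne\infty$, we have $\Phi(b+c)\ne\Phi(a)$. By the previous case, $s=a+b+c$ lies in $R_0$ and $j(s)=j(a)+j(b)+j(c)$. This settles the case $a+b=0$. Otherwise let $d=(a+b)^{-1}$. If $\eps(d)=0$, then $\eps(sd)=0$, while $\eps(sd)=\eps(1+cd)=1$ by the previous case. Therefore $a+b\in R_0$, so that $j(s)=j(a+b)+j(c)$. The claim is proved.

Consequently $R=\{a\in R_0:\eps(a)\in O\}$ is a valuation ring of $K$, the map $\eps:R\to O$ is a ring homomorphism, and $\partial a=\eps(a)\Phi(a)$ is a derivation $R\to O^2$. Take $R'$ and $h$ as in \eqref{unit}. Since $R'$ is \'etale over $R$, the derivation extends to $R'\to R'\otimes_RO^2$, and
\[
\eps(h^n)\Phi(h^n)=\partial(h^n)=nh^{n-1}\partial h.
\]
Here $\eps(h^n)$ is a unit and $R'\otimes_RO$ is faithfully flat over $O$. Hence $\Phi(h^n)\in nO^2$, and so $\Phi(f)\in nO^2$.
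\end{proof}

Only a finite part of the hypothesis on $\Phi$ is really needed. To express this, we call \emph{datum} the choice of a lattice $\Lambda$, of finitely many pairs $a_j,b_j\in\Lambda$, and of a power $N\ge n$ of $p$. A pair $f,g\in\Lambda$ is \emph{null} if, for every valuation ring $O$ of mixed characteristic and every homomorphism $\Phi:\Lambda\to O^2$,
\[
\Phi(a_j)\wedge\Phi(b_j)\in NO\ \text{ for all }j\quad\Longrightarrow\quad\Phi(f)\wedge\Phi(g)\in nO.
\]
A \emph{realization} of the datum in a field $F\supseteq k$ is a homomorphism $s:\Lambda\to F^*$ such that $\{sa_j,sb_j\}\in NK_2(F)$ for all $j$. A class in $H^2(F,\Z/n)$ is \emph{null} if it equals $(sf,sg)$ for some datum, some realization and some null pair. This property is preserved by field extensions. Finally, a class on a $k$-scheme is \emph{null} if it is null over every residue field.

\begin{proposition}\label{datum}
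Let finitely many admissible pairs in $K$ be given. Then there are a datum and a realization of it in $K$ such that each given pair is, up to roots of unity, the image of a null pair.
\end{proposition}

\begin{proof}
Consider one admissible pair $f,g$. For a finite set $\Sigma\subset K-\{0,1\}$, let $\Lambda_\Sigma\subset K^*$ be generated by $f$, $g$ and the elements $c,1-c$ with $c\in\Sigma$. We claim that for suitable $\Sigma$ and $N$, every $\Phi:\Lambda_\Sigma\to O^2$ with $\Phi(c)\wedge\Phi(1-c)\in NO$ for all $c\in\Sigma$ satisfies $\Phi(f)\wedge\Phi(g)\in nO$.

If not, choose a counterexample for each $(\Sigma,N)$, and take their ultraproduct along an ultrafilter containing all the final segments of this directed set. We get a valuation ring $O_1$ of mixed characteristic and a homomorphism $\Phi:K^*\to O_1^2$. It satisfies $\Phi(f)\wedge\Phi(g)\notin nO_1$, while all the $\Phi(c)\wedge\Phi(1-c)$ lie in the prime ideal $\mathfrak p=\bigcap_mp^mO_1$. This contradicts Lemma \ref{key} for $O=O_1/\mathfrak p$.

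Now choose $\Sigma$ and $N\geq n$ which work for all the given pairs, and let $\Lambda$ be a complement to the torsion in the group generated by all the elements involved. For $a_j,b_j$ take the projections to $\Lambda$ of $c,1-c$, where $c\in\Sigma$.
\end{proof}

\begin{lemma}\label{extend}
Let $X$ be a smooth integral $k$-variety. Every null class in $H^2(k(X),\Z/n)$ extends to a null class in $H^2(X,\Z/n)$.
\end{lemma}

\begin{proof}
Write the class as $(sf,sg)$. Let $v$ be the valuation of a prime divisor, $\partial_v$ its tame symbol, and $\bar a\in k(v)^*$ the leading coefficient of $sa$ with respect to a fixed uniformizer. Choose a finitely generated subgroup $M\subset k(v)^*$ containing $-1$, all the $\bar a$, and an $N$-th root of each $\partial_v\{sa_j,sb_j\}$. For $\psi\in\Hom(M,\Z)$, the map $\Phi(a)=(\psi(\bar a),v(sa))$ satisfies $\Phi(a)\wedge\Phi(b)=\pm\psi(\partial_v\{sa,sb\})$. Taking $O=\Z_{(p)}$ we see that $n$ divides $\psi(\partial_v\{sf,sg\})$ for all $\psi$. So $\partial_v\{sf,sg\}$ is a root of unity times an $n$-th power, and therefore an $n$-th power. By purity for the Brauer group and the Kummer sequence, our class extends to some $\beta\in H^2(X,\Z/n)$.

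Let $x\in X$. Identify $\widehat\cO_{X,x}$ with $k(x)[[t_1,\dots,t_m]]$, and embed it in the field $F$ of iterated Puiseux series in the $t_i$ over $k(x)$. The fields $F$ and $k(x)$ have the same absolute Galois group, and $\beta_F$ is the image of $\beta(x)$. Every element of $F^*$ agrees with its leading coefficient up to an $N$-th power. So the leading coefficients of $s$ form a realization $s'$ in $k(x)$, and $\beta(x)=(s'f,s'g)$.
\end{proof}

\section{A vanishing theorem}

We fix an embedding $\Qb\subset\Qb_p\subset\mathbb C_p$ and put $\varpi=\zeta_p-1$. Unless otherwise indicated, differentials are relative to the ring of integers $\Zp$ of $\Qb_p$. We use three known results.
\begin{itemize}
\item[(a)] If $O\supseteq\Zp$ is a valuation ring of mixed characteristic, then $\Omega^1_O$ is torsion-free and $H_1(\mathbb L_{O/\Zp})=0$ \cite[Theorems 6.5.8 and 6.5.20]{GR}.
\item[(b)] The $n$-torsion of $\Omega^1_{\Zp/\Z_p}$ is free over $\Zp/n$ on one generator $e$, which can be chosen so that $d\zeta_n/\zeta_n=\varpi e$ \cite[Th\'eor\`eme 1]{Fo}.
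\item[(c)] Let $Z$ be a proper $\mathbb C_p$-scheme, with adic space $\mathcal Z$. The kernel and cokernel of
\[
H^i(Z,\Z/n)\otimes\cO_{\mathbb C_p}\longrightarrow H^i(\mathcal Z_{\text{\'et}},\cO^+/n)
\]
are killed by the maximal ideal of $\cO_{\mathbb C_p}$ (\cite[Theorem 3.17]{Sz} and d\'evissage). In particular $H^i(Z,\Z/n)$ injects into the right-hand side.
\end{itemize}

The next construction goes back to Fontaine and Faltings; see \cite{He} for a much more precise study.

\begin{lemma}\label{lambda}
Let $F\supseteq\mathbb C_p$ be a henselian valued field of rank one, and let $O$ and $\overline O$ be the valuation rings of $F$ and $\overline F$. There is an $O$-linear map $\lambda:\Omega^2_O\to H^2(F,\overline O/n)$ such that $\lambda(da\wedge db)=\varpi^2ab\cdot(a,b)$ for all nonzero $a,b\in O$.
\end{lemma}

\begin{proof}
The module $\Omega=\Omega^1_{\overline O/\Z_p}$ is $n$-divisible. By (a) and (b) its $n$-torsion is $(\overline O/n)e$. The boundary map of multiplication by $n$ on $\Omega$ gives
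\[
\lambda_1:\Omega^1_{O/\Z_p}\longrightarrow H^0(F,\Omega)\longrightarrow H^1(F,\overline O/n).
\]
This factors through $\Omega^1_O$, because $\Omega^1_{\Zp/\Z_p}$ is divisible. If $a=\alpha^n$, then $da=n\alpha^{n-1}d\alpha$. If moreover $\sigma\alpha=\zeta_n^i\alpha$, then $(\sigma-1)(\alpha^{n-1}d\alpha)=ia\,d\zeta_n/\zeta_n$. Thus $\lambda_1(da)=\varpi a\cdot(a)$. Since $(a,a)=(a,-1)=0$, the pairing $\lambda_1\cup\lambda_1$ is alternating, and it defines $\lambda$.
\end{proof}

Let $\delta$ be the Bockstein homomorphism of $0\to\Z/n\to\Z/n^2\to\Z/n\to0$. Given six classes $\beta_i$ of degree $2$, we consider the class of degree $15$
\[
A(\beta)=\prod_{i=1}^3\beta_i\cdot\delta\beta_{i+3}.
\]

\begin{theorem}\label{vanishing}
Let $Z$ be a proper $\mathbb C_p$-scheme of dimension at most $8$, and let $\beta_1,\dots,\beta_6\in H^2(Z,\Z/n)$ be null. Then $p^{30}A(\beta)=0$ in $H^{15}(Z,\Z/n)$.
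\end{theorem}

\begin{proof}
Let $\nu$ be the projection from the \'etale site of $\mathcal Z$ to the topological space $|\mathcal Z|$. For a power $m$ of $p$ we put
\[
\mathcal H_m=R^2\nu_*\Z/m,\qquad\mathcal K=R\nu_*(\cO^+/n),\qquad\mathcal G=R^2\nu_*(\cO^+/n),
\]
and we let $\Omega^2$ be the sheaf of $2$-forms of the sheaf of rings $\cO^+$ on $|\mathcal Z|$.

We recall the stalks of these sheaves \cite[\S2.6]{Hu}. Let $x\in|\mathcal Z|$ have valued residue field $(F,F^+)$, and let $y$ be its generization of rank one. The stalk of $R^q\nu_*\Z/m$ at $x$ is $H^q(F,\Z/m)$. Since $\cO^+_x/m=F^+/m$, the stalk of $\Omega^2/m$ is $\Omega^2_{F^+}/m$. The stalk $\mathcal G_y$ is the target of the map in Lemma \ref{lambda}. The kernel of $\mathcal G_x\to\mathcal G_y$ is killed by the maximal ideal of $\cO_{\mathbb C_p}$, since the corresponding generization maps between geometric stalks of $\cO^+/n$ have kernel and cokernel killed by it.

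For $a\in F^*$ choose $c\in\Qb_p^*$ with $|p|\le|ca|\le1$ at $x$, and put
\[
\ell(a)=\frac p{ca}\,d(ca)\in\Omega^1_{F^+}.
\]
By (a) the modules $\Omega^q_{F^+}$ are flat, so they embed in $\Omega^q_F$, where $\ell(a)$ becomes $p\,da/a$. Hence $\{a,b\}\mapsto\ell(a)\wedge\ell(b)$ is a homomorphism $K_2(F)\to\Omega^2_{F^+}$. The formula for $\ell$ makes sense in a neighbourhood of $x$, so we obtain maps of sheaves $d_m:\mathcal H_m\to\Omega^2/m$. They form a morphism between the exact sequences
\begin{equation}\label{two}
0\to\mathcal H_n\to\mathcal H_{n^2}\to\mathcal H_n\to0,\qquad
0\to\Omega^2/n\to\Omega^2/n^2\to\Omega^2/n\to0.
\end{equation}
The second is exact by flatness. The first is exact because $R^q\nu_*\Z/n^2\to R^q\nu_*\Z/n$ is surjective for $q\le2$.

Next, $\Omega^2$ is locally generated by the forms $da\wedge db$ with $a,b$ units of $\cO^+$. Send such a form to $p\varpi^2ab\cdot(a,b)\in\mathcal G$. Without the factor $p$, this rule respects all relations at the points of rank one, by Lemma \ref{lambda}. With the factor $p$ it therefore respects them at all points, and defines a map $\Omega^2/n\to\mathcal G$. For the same reason its composite with $d_n$ is $p^3\varpi^2$ times the natural map $\mathcal H_n\to\mathcal G$. We conclude that $p^5$ times the natural map factors through $d_n$.

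Now let $\beta\in H^2(Z,\Z/n)$ be null, with image $\bar\beta\in H^0(|\mathcal Z|,\mathcal H_n)$. We claim that $d_n\bar\beta=0$. At $x$ write $\beta=(sf,sg)$, and write each $\{sa_j,sb_j\}$ as $N$ times a sum of symbols. Choose a finitely generated submodule $M\subset\Omega^1_{F^+}$ containing $\ell(s\Lambda)$ and the values of $\ell$ on the entries of these symbols. Then $M$ is free and $\ell(sa_j)\wedge\ell(sb_j)\in N\bigwedge^2M$. Applying the definition of a null pair to each pair of coordinates on $M$, we get $\ell(sf)\wedge\ell(sg)\in n\bigwedge^2M$, as claimed.

It follows that $p^5\beta$ maps to zero in $H^0(|\mathcal Z|,\mathcal G)$. So its image in $H^2(|\mathcal Z|,\mathcal K)$ comes from $H^2(|\mathcal Z|,\tau_{\le1}\mathcal K)$.

By the surjectivity noted after \eqref{two}, the Bockstein triangle remains a triangle after applying $\tau_{\le2}R\nu_*$. So $\delta\beta$ lifts to a class in $H^3(|\mathcal Z|,\tau_{\le2}R\nu_*\Z/n)$ whose image in $H^1(|\mathcal Z|,\mathcal H_n)$ is the boundary of $\bar\beta$. Under $d_n$ this goes to the boundary of $d_n\bar\beta=0$. Hence $p^5$ times it vanishes in $H^1(|\mathcal Z|,\mathcal G)$, and the image of $p^5\delta\beta$ in $H^3(|\mathcal Z|,\mathcal K)$ comes from $H^3(|\mathcal Z|,\tau_{\le1}\mathcal K)$.

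Multiplying six such classes, we find that the image of $p^{30}A(\beta)$ comes from $H^{15}(|\mathcal Z|,\tau_{\le6}\mathcal K)$. The space $|\mathcal Z|$ is spectral of Krull dimension at most $8$, so it has cohomological dimension at most $8$ \cite{Sche}. As $15>8+6$, the last group is zero. We conclude by (c).
\end{proof}

Let now $X$ be a smooth projective $k$-variety with six null classes $\beta_i\in H^2(X,\Z/n)$. If $k'/k$ is finite and $z$ is a cycle of dimension $7$ on $X_{k'}$, we push $A(\beta)\cup\mathrm{cl}(z)$ forward to $\Spec k'$ and obtain a character
\[
\theta(z)=\int_zA(\beta)\in H^1(k',\Z/n).
\]
Every such character dies over $\Qb$. The point is that it still obstructs rational equivalence over $\Qb$.

\begin{corollary}\label{obstruction}
If the class of $z$ in $A_7(X_{\Qb})/n$ is zero, then $p^{30}\theta(z)=0$.
\end{corollary}

\begin{proof}
There is a closed subscheme $Z\subset X_{k'}$ of dimension at most $8$, containing the support of $z$, such that $z$ vanishes in $A_7(Z_{\Qb})/n$. Indeed we can take the union of the subvarieties occurring in a relation and of their conjugates.

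The class of $z$ in the \'etale homology of $Z$ is a morphism of complexes of Galois modules $R\Gamma(Z_{\Qb},\Z/n)\to\Z/n[-14]$, which induces $\int_z$. On $H^{14}(Z_{\Qb},\Z/n)$ this morphism is zero. By Theorem \ref{vanishing}, the restriction of $p^{30}A(\beta)$ to $Z$ vanishes geometrically. So it defines an element of $H^1(k',H^{14}(Z_{\Qb},\Z/n))$, and $p^{30}\theta(z)$ is the image of this element under the zero map.
\end{proof}

\section{Cycles with independent conjugates}

Our cycles will be images of products $C\times S^3$, where $C$ is a curve and $S$ is a fixed surface. The arithmetic comes from the curve.

\begin{lemma}\label{curve}
Let $L$ be a number field containing $\mu_n$. There are a prime $l\ne p$, a place $v_1$ of $L$ above $l$, a finite extension $L'/L$ in which $l$ splits completely, a smooth proper curve $\mathcal C$ of genus $3$ over $\cO_{L'}$ with generic fibre $C$, and classes $u_1,u_2,u_3\in H^1(\mathcal C,\Z/n)$, each of order $n$ on $C_{\Qb}$, with the following property. The character
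\[
\theta_C=\int_Cu_1u_2u_3\in H^1(L',\Z/n)
\]
is unramified above $l$. Its value on the Frobenius of a place above $l$ is $1$ if the place lies above $v_1$, and $0$ otherwise.
\end{lemma}

\begin{proof}
Consider the Hilbert scheme of pointed, tricanonically embedded smooth curves of genus $3$, which is smooth over $\Z$. Triples of \'etale $\Z/n$-torsors on such a curve, trivialized at the marked point, are parametrized by a separated \'etale scheme of finite type over it. In characteristic zero, the triples which are a basis of a Lagrangian submodule of $H^1(C,\Z/n)$ form a geometrically irreducible component, since the mapping class group surjects onto $Sp_6(\Z/n)$. Let $\mathcal M$ be the corresponding connected component over $\Z$.

The smooth morphism $\mathcal M\to\Spec\Z$ is surjective. This is clear away from $p$. An ordinary curve of genus $3$ over $\overline\F_p$ has $H^1(-,\Z/n)\simeq(\Z/n)^3$ and $H^2(-,\Z/n)=0$. So a basis of the first group lifts to a basis of a Lagrangian, and gives a point of $\mathcal M$ above $p$.

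Integration of $u_1u_2u_3$ along the universal curve defines a $\Z/n$-torsor over $\mathcal M_{\Z[\mu_n,1/p]}$. Its monodromy along an element of the Torelli group is the triple cup product on the mapping torus. This is the Johnson homomorphism, which surjects onto $\bigwedge^3H_1(C,\Z)$ \cite{Jo}. Hence the torsor is geometrically connected. Choose a large prime $l$ which splits completely in $L$, and a place $v_1\mid l$. By the Lang--Weil estimates, for each place $v\mid l$ there is a point of $\mathcal M(\cO_L/v)$ at which the Frobenius of the torsor is $1$ if $v=v_1$, and $0$ otherwise. Let $U_v\subset\mathcal M(\cO_{L_v})$ be the nonempty open set of its lifts.

We now apply the theorem of Moret-Bailly \cite[Th\'eor\`eme 1.3]{MB}. It says that a separated irreducible scheme of finite type, surjective over $\cO_L[1/l]$ and with geometrically irreducible generic fibre, has a point over $\cO_{L'}[1/l]$ for a finite extension $L'$ in which the places $v\mid l$ split completely; moreover its localizations above $v$ can be required to lie in a given nonempty open set of smooth $L_v$-points. We use the sets $U_v$. The resulting point is integral above $l$ too, and it gives the required curve.
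\end{proof}

\begin{lemma}\label{surface}
There are a number field $L_0\supseteq\mu_{n^2}$, a smooth projective geometrically connected surface $S$ over $L_0$, and classes $u,x,x'\in H^1(S,\Z/n)$ such that:
\begin{itemize}
\item[(i)] $u$ extends to an \'etale torsor over every valuation ring of $L_0(S)$;
\item[(ii)] for every valuation ring of $L_0(S)$ in which $p$ is invertible, $x$ and $x'$ are the Kummer classes of units;
\item[(iii)] $\int_Su\,x'\,\delta x=\pm1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $C_1$ be a curve given by Lemma \ref{curve}, and let $u=u_1$. After enlarging the ground field there is $w\in H^1(C_1,\Z/n)$ with $\int_{C_1}uw=1$, and $w$ extends to the smooth proper model away from $p$. Let $\widetilde C_1\to C_1$ be the corresponding cover. Let $C_0$ be the smooth projective curve $y^n=t(t^n-1)$, and put $S=(C_0\times\widetilde C_1)/\mu_n$. The action is free, so $S$ is smooth. It has projections to $C_1$ and to the $t$-line. Over its function field, the Kummer class of $\phi=t(t^n-1)$ is $\pm w$.

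We pull $u$ back to $S$; then (i) follows from the valuative criterion of properness. Let $v$ be a valuation with $v(p)=0$. The same criterion, applied to $w$, shows that $v(\phi)$ is divisible by $n$. The differences of the roots of $\phi$ are units. So either $v(t)<0$, and all the $n+1$ linear factors of $\phi$ have the same value, or at most one of them has nonzero value. In both cases $v(t)$ and $v(t-1)$ are divisible by $n$. Thus $x=(t)$ and $x'=(t-1)$ extend to $S$ and satisfy (ii).

The divisor of $t$ on $S$ is $nF_0-nF_\infty$, where $F_0$ and $F_\infty$ project isomorphically to $C_1$. So $\delta x=\pm[F_0-F_\infty]$. On $F_0$ we have $x'=(-1)=0$. The function $t^n(t-1)/\phi$ equals $1$ on $F_\infty$, so $x'=\pm w$ there. This gives (iii).
\end{proof}

We now attach a variety to a datum. Choose a basis $I$ of $\Lambda$ and let $V=\Hom(\Lambda,\mu_N)=\mu_N^I$. We embed $\mu_N^2$ in $PGL_N$ in the usual way, by means of a diagonal matrix and a cyclic permutation matrix. The group $V$ acts on
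\[
W=(\PP^1)^I\times\prod_j\PP^{N-1},
\]
by multiplication on the first factors, and through $(a_j,b_j):V\to\mu_N^2$ on the others. We let $X\to W/V$ be the resolution of singularities which is functorial for smooth morphisms \cite[Theorem 3.36]{Ko}.

The open subset $(\Gm^I\times\prod_j\PP^{N-1})/V$ of $X$ is the fibre product, over $\Gm^I/V=\Spec k[\Lambda]$, of the Severi--Brauer schemes of the symbols $(a_j,b_j)$ of degree $N$. Therefore the datum has a tautological realization in $k(X)$. Conversely, every realization in a field $K$ comes from a $K$-point of this open set.

\begin{proposition}\label{cycles}
Let $\rho$ be a nontrivial irreducible continuous representation of $\Gamma$ over $\F_p$. For a suitable datum, $\rho$ is a subquotient of $A_*(X_{\Qb})/p$.
\end{proposition}

\begin{proof}
Choose a finite Galois extension $L/\Q$ containing $L_0$, such that $\rho$ factors through the image $\Delta$ of $\Gamma$ in $\Gal(L/\Q)$. Take $C$ over $L'$ as in Lemma \ref{curve}, and consider the $7$-fold $Y=C\times S^3$ over $k'=L'k$. On $Y$ we have the six classes
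\[
\gamma_i=u^{(i)}x'^{(i)},\qquad\gamma_{i+3}=u_i\,x^{(i)}\qquad(i=1,2,3),
\]
where the superscript indicates the copy of $S$. We have $\delta(u_ix)=\delta u_i\cdot x-u_i\cdot\delta x$, and the class $ux'x$ has degree $3$, so its integral over $S$ is zero. Hence
\[
\int_YA(\gamma)=\pm\,\theta_C|_{k'}.
\]

Over $k'(Y)$ each $\gamma_i$ is the symbol of an admissible pair. Proposition \ref{datum} gives a datum with six null pairs, and a realization of it in $k'(Y)$. Let $X$ be the variety of this datum. By Lemma \ref{extend} the null pairs give null classes $\beta_i\in H^2(X,\Z/n)$. We stress that $X$ and the $\beta_i$ are defined over $k$. The realization gives a morphism $\widetilde Y\to X_{k'}$, for some smooth projective $\widetilde Y$ birational over $Y$. The pull-back of $\beta_i$ agrees generically with $\gamma_i$, so the difference is the first Chern class of a line bundle, which modulo $n$ we can take to be very ample. These six line bundles define a morphism
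\[
\varphi:\widetilde Y\longrightarrow X'_{k'},\qquad X'=X\times(\PP^m)^6.
\]
Subtract from $\beta_i$ the $i$-th hyperplane class. We obtain null classes $\beta'_i$ on $X'$, defined over $k$, with $\varphi^*\beta_i'=\gamma_i$. For these classes the cycle $z=\varphi_*[\widetilde Y]$ has $\theta(z)=\pm\theta_C|_{k'}$.

Suppose that a finite sum $\sum_{\sigma\in\Gamma}a_\sigma\sigma z$ vanishes in $A_7(X'_{\Qb})/n$. Let $L''$ be the Galois closure of $L'$ over $\Q$, and let $\psi\in H^1(L'',\Z/p)$ be the reduction modulo $p$ of $\sum a_\sigma\sigma\theta_C$. Since $n=p^{31}$, Corollary \ref{obstruction} says that $\psi$ vanishes over $L''k$. So $\psi$ factors through the cyclotomic character. As $l$ splits completely in $L''$, it follows that $\psi$ has the same value on the Frobenius elements of all the places above $l$.

On the other hand, by Lemma \ref{curve}, the value at a place above $\tau v_1$, for $\tau\in\Delta$, is $\sum_{\sigma|_L=\tau}a_\sigma$. Hence this sum is independent of $\tau$ modulo $p$. In other words, $\sigma z\mapsto\sigma|_L$ defines a surjection from the $\Gamma$-submodule of $A_7(X'_{\Qb})/n$ generated by $z$ onto
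\[
\F_p[\Delta]\big/\F_p\cdot\textstyle\sum_{\tau\in\Delta}\tau .
\]
This module has $\rho$ as a subquotient. Finally, $A_7(X'_{\Qb})/n$ has a finite filtration whose graded pieces are quotients of $A_7(X'_{\Qb})/p$, and the latter is a sum of groups $A_i(X_{\Qb})/p$.
\end{proof}

\section{Finite groups, semisimple groups and tori}

Fix an irreducible continuous representation $\rho$ of $\Gamma$ over $\F_p$. For a scheme or a quotient stack $\mathcal Y$ over $k$, let $\Ch(\mathcal Y)$ be the total Chow group of $\mathcal Y_{\Qb}$ modulo $p$. We say that $\mathcal Y$ \emph{carries} $\rho$ if $\rho$ is a subquotient of $\Ch(\mathcal Y)$. By the localization sequence, $\mathcal Y$ carries $\rho$ if an open substack does. Conversely, if $\mathcal Y$ carries $\rho$, then so does one stratum of any finite stratification.

\begin{lemma}\label{torsor}
Let $\mathcal Y'\to\mathcal Y$ be a torsor under a product of general linear groups, for instance a split torus, with $\mathcal Y$ smooth. Then $\mathcal Y$ carries $\rho$ if and only if $\mathcal Y'$ does.
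\end{lemma}

\begin{proof}
The ring $\Ch(\mathcal Y')$ is the quotient of $\Ch(\mathcal Y)$ by the ideal generated by the Chern classes of the torsor, which are $\Gamma$-invariant. Take the least codimension in which $\rho$ occurs in $\Ch(\mathcal Y)$. In that codimension the ideal is a quotient of a sum of groups of lower codimension, so $\rho$ does not occur in it.
\end{proof}

The next lemma is a version of Duflot's localization argument; compare \cite[Chapter 6]{To2} and \cite{Hem}.

\begin{lemma}\label{fixed}
\emph{(i)} Let a split torus $D$ act on a smooth $k$-variety $Y$, and let $B\subset D$ be a finite $p$-subgroup. If $Y^B$ carries $\rho$, so does $Y$.

\emph{(ii)} Let $G$ be an affine algebraic $k$-group and $B\subset G(k)$ a finite abelian $p$-subgroup. If the classifying stack of the centralizer $Z_G(B)$ carries $\rho$, so does $BG$.
\end{lemma}

\begin{proof}
(i) By induction, using the action of $D/\mu_p$ on $Y^{\mu_p}$, we may assume $B=\mu_p$. Let $i:F\to Y$ be a component of $Y^B$ carrying $\rho$. The composite $i^*i_*$ on $\Ch([F/D])$ is multiplication by the Euler class of the normal bundle. The map $D\times\mu_p\to D$ induces a split injection of rings $\Ch([F/D])\to\Ch([F/D])[t]$. It sends the Euler class to a polynomial with leading coefficient in $\F_p^*$, because $\mu_p$ has no invariants in the normal bundle. So $i_*$ is injective, and we conclude by Lemma \ref{torsor}.

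(ii) Embed $G$ in $GL_m$ so that $B$ is diagonal, and let $M$ be the centralizer of $B$ in $GL_m$, a product of general linear groups. The $M$-orbit $M/Z_G(B)$ of the base point of $GL_m/G$ is open in $(GL_m/G)^B$, as one sees on tangent spaces. It carries $\rho$ by Lemma \ref{torsor}. Then $GL_m/G$ carries $\rho$ by (i), and $BG$ does by Lemma \ref{torsor} again.
\end{proof}

\begin{lemma}\label{resolution}
If the variety $X$ of a datum carries $\rho$, so does the stack $[W/V]$.
\end{lemma}

\begin{proof}
For a subgroup $B\subseteq V$ let $W_B$ be the locus of points with stabilizer exactly $B$. There are a subgroup $B$ and a connected component $Z$ of the smooth variety $W_B/V$ whose preimage $X_Z$ in $X$ carries $\rho$. Let $E=\bigoplus_{i=1}^cE_i$ be the representation of $B$ normal to $W^B$ along $Z$, written as a sum of lines.

We first show that Zariski-locally along $Z$ there is a smooth morphism $W/V\to E/B$ whose fibre over the origin is $Z$. Near a given orbit in $W_B$, every character of $V/B$ is the character of an invertible semi-invariant function, because $V/B$ acts freely on $W_B$ and $V$ is diagonalizable. For the same reason the ideal of $W^B$ is generated there by $V$-semi-invariants $y_1,\dots,y_c$, on which $B$ acts as on the coordinates of $E$. Let $M\subseteq\Z^c$ be the lattice of the exponents of the $B$-invariant Laurent monomials. Working on a basis of $M$, choose a homomorphism $m\mapsto e_m$ to the invertible semi-invariants such that $y^m/e_m$ is $V$-invariant. These functions, for $m\in M\cap\mathbb N^c$, define a morphism to $E/B$. \'Etale-locally $W/V$ is $W/B$, and $e$ extends to a homomorphism from $\Z^c$ to the $B$-invariant units. The rescaled $y_i$ are then again normal coordinates, and our morphism becomes the projection $W^B\times E/B\to E/B$. So it is smooth near $Z$.

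By functoriality of the resolution, $X_Z\to Z$ is Zariski-locally trivial, and its fibre $F$ is the central fibre of the resolution of $E/B$. Again by functoriality this resolution is toric. So $F$ is a finite union of split torus orbits, and $A_*(U\times F)=A_*(U)\otimes A_*(F)$ for every $U$ \cite{To4}. Choose a trivialization over a dense open subset of $Z$, and take the closures in $X_Z$ of the products of this subset with the orbits. The resulting cycles are defined over $k$ and generate the Chow groups of the generic fibre. By the formula just quoted they generate the Chow groups of every fibre. By noetherian induction they generate $\Ch(X_Z)$ as a module over $\Ch(Z)$. Hence $Z$ carries $\rho$, and so does $[W^B/(V/B)]$.

Finally let $D=\Gm^I\supset V$ and $Y=(W\times D)/V$. Then $[Y^B/(D/B)]=[W^B/(V/B)]$ and $[Y/D]=[W/V]$. Lemmas \ref{torsor} and \ref{fixed} complete the proof.
\end{proof}

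Let us call \emph{Heisenberg group} a central extension $H$ of $V=(\Z/N)^I$ by a split torus $\Gm^r$ which is induced from an extension by $\mu_{p^\infty}^r$. Since this last group is divisible, $H$ is determined by its commutator, which consists of $r$ alternating forms $V\times V\to\Z/N$.

The action of $V$ on the projective spaces in $W$ lifts to a linear action of a Heisenberg group $H$ on the corresponding vector spaces. Then $[W/V]$ is open in a vector bundle over $BH$. So Proposition \ref{cycles} and Lemma \ref{resolution} give the following, the case of the trivial representation being obvious.

\begin{proposition}\label{heis}
There is a Heisenberg group $H$ such that $BH$ carries $\rho$.
\end{proposition}

To reach connected groups, we realize $H$ inside a centralizer.

\begin{lemma}\label{centralizer}
Let $H$ be a Heisenberg group. There are a split connected reductive group $G$, which is a central extension of a power $PGL_N^J$ by a split torus, and a finite abelian $p$-subgroup $B\subset G(k)$, such that $H$ is a direct factor of $Z_G(B)$ and the image of $Z_G(B)$ in $PGL_N^J$ lies in $(\mu_N^2)^J$.
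\end{lemma}

\begin{proof}
Adding cyclic direct factors to $H$, we may assume $|I|\ge3$. Consider the set $I\times\{1,2\}$, and call the first coordinate of an element its index. Let $J$ consist of the ordered pairs $uv$ and the ordered triples $uvw$ of elements with distinct indices. Let $E=((\Z/N)^2)^J\subset PGL_N^J$. Each $c\in\Z^J$ defines an alternating form $\sum_jc_j\,e_j\wedge e'_j$ on $E$. We embed $E_0=(\Z/N)^{I\times\{1,2\}}$ in $E$ by sending $\xi$ to the element with components
\[
e_{uv}=(\xi_u,\xi_v),\qquad e_{uvw}=(\xi_u,\xi_v+\xi_w).
\]
The map $E_0\to V$ with coordinates $\xi_{i1}-\xi_{i2}$ is split surjective; let $R$ be its kernel. Every alternating form on $V$, pulled back to $E_0$, is defined by some $c\in\Z^J$.

Let $\mathcal R$ be the following family of elements of $\Z^J$: one element defining each of the $r$ commutator forms of $H$, together with all the
\[
[uv]+[vu],\qquad[uvw]-[uv]-[uw].
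\]
These last forms vanish on $E_0$. So $R$ is orthogonal to $E_0$ for all the forms in $\mathcal R$. Conversely, suppose that $e=(x_j,y_j)_{j\in J}$ is orthogonal to $R$ for all of them. The coordinates of an element of $R$ at distinct indices are arbitrary. Therefore
\[
y_{uv}=x_{vu},\qquad x_{uvw}=x_{uv}=x_{uw},\qquad y_{uvw}=y_{uv}+y_{uw}.
\]
Since $|I|\geq 3$, it follows that $x_{uv}$ depends only on $u$, and that $e\in E_0$. Thus $R^\perp=E_0$.

The family $\mathcal R$ defines a homomorphism from the centre $\Gm^J$ of $GL_N^J$ to $\Gm^{\mathcal R}$. Let
\[
G=(GL_N^J\times\Gm^{\mathcal R})/\Gm^J
\]
be the push-out. The commutator on the preimage of $E$ in $G$ is given by the forms in $\mathcal R$. The preimage of $R$ is thus abelian, and it splits as $B\times\Gm^{\mathcal R}$. Now $R$ projects onto each factor $(\Z/N)^2$, and this group is its own centralizer in $PGL_N$. Hence $Z_G(B)$ is the preimage of $R^\perp=E_0$. Comparing commutators, we see that it is the product of $H$, of $R$ and of a split torus.
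\end{proof}

\begin{theorem}\label{main}
Let $\rho$ be an irreducible continuous representation of $\Gal(\Qb/\Q)$ over $\F_p$. Then $\rho$ is a subquotient of $A^*_{G_{\Qb}}/p$ for some split semisimple group $G$ over $\Q$, and also for some constant finite $p$-group $G$ of class at most $2$.
\end{theorem}

\begin{proof}
Let $\rho_0$ be an irreducible constituent of $\rho|_\Gamma$. By Proposition \ref{heis}, some Heisenberg group $H$ has $BH$ carrying $\rho_0$.

Choose lifts of $p$-power order of generators of $V$. They generate a finite normal $p$-subgroup $P\subset H$ of class at most $2$, and $H/P$ is a split torus. So $BP$ carries $\rho_0$ by Lemma \ref{torsor}. Next, by Lemma \ref{fixed}, the classifying stack of the reductive group of Lemma \ref{centralizer} carries $\rho_0$. By Lemma \ref{torsor} so does that of its derived subgroup, which is a central quotient of $SL_N^J$.

In both cases we have a group $G$ over $\Q$ of the required kind, and an irreducible $\Gal(\Qb/\Q)$-subquotient $\rho'$ of $\Ch(BG)$ such that $\Hom_\Gamma(\rho,\rho')\ne0$. The group $\Gal(k/\Q)=\Z_p^*$ acts on this $\F_p$-vector space and has an eigenvector in it. Therefore $\rho\simeq\rho'\otimes\chi^j$ for some $j\geq0$, where $\chi$ is the mod $p$ cyclotomic character.

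It remains to remove the twist, which is trivial if $p=2$. We have
\[
\Ch(B(G\times\Z/p))=\Ch(BG)[\xi],\qquad\Ch(B(G\times\Z/p\times\mu_p))=\Ch(BG)[\xi,\eta],
\]
where the Galois group acts on $\xi$ through $\chi$ and fixes $\eta$. In the finite case we can thus take $G\times\Z/p$. For odd $p$, the class $\xi^p\eta-\xi\eta^p$ extends from $\Z/p\times\mu_p$ to $PGL_p$ \cite{Vi}, and the Galois group acts on it through $\chi$. So the image of $\Ch(B(G\times PGL_p))$ in $\Ch(BG)[\xi,\eta]$ contains a copy of $\Ch(BG)\otimes\chi^j$. In the semisimple case we can thus take $G\times PGL_p$.
\end{proof}

\begin{corollary}\label{faithful}
For every number field $L\subset\Qb$ there is a split semisimple group $G$ over $\Q$ such that every automorphism of $\Qb$ acting trivially on $A^*_{G_{\Qb}}$ fixes $L$ pointwise. In particular, for a subfield $F\subseteq\Qb$, the map $A^*_{G_F}\to A^*_{G_{\Qb}}$ can be surjective only if $L\subseteq F$. The same holds for some finite group.
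\end{corollary}

\begin{proof}
We may assume that $L/\Q$ is Galois. Choose $p$ prime to its degree. Then the irreducible representations of $\Gal(L/\Q)$ over $\F_p$ have trivial common kernel. Apply Theorem \ref{main} to each of them, and take the product of the groups obtained.
\end{proof}

We conclude by returning to tori. Here $\Gamma$ acts through the constant field.

\begin{corollary}\label{tori}
Let $\rho$ be a nontrivial irreducible continuous representation of $\Gamma$ over $\F_p$. There are a field $K=\Q(t_1,\dots,t_m)$ and a $K$-torus $T$ with the following properties. The torus $T$ is the quotient of a permutation torus by a split torus, it is split by $K(\zeta_N,t_1^{1/N},\dots,t_m^{1/N})$ for a power $N$ of $p$, and $\rho$ is a subquotient of the kernel of the base-change homomorphism for $T$ over $\Qb(t_1,\dots,t_m)$.
\end{corollary}

\begin{proof}
Take $H$ as in Proposition \ref{heis}, and $G$ and $B$ as in Lemma \ref{centralizer}. Let $G_1=T_0\rtimes(\Z/N)^J$ be the subgroup of $G$ generated by the diagonal maximal torus $T_0$ and the cyclic permutation matrices. It contains $Z_G(B)$, so $BG_1$ carries $\rho$ by Lemma \ref{fixed}. Let $G_1$ act on $\Gm^J$ by translations, through its quotient $(\Z/N)^J=\mu_N^J$. By Lemma \ref{torsor} the stack $\mathcal Y=[\Gm^J/G_1]$ carries $\rho$.

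The $N$-th power gives a map $\mathcal Y\to\Gm^J$. Its generic fibre is the classifying stack of the base change to $k(t_j:j\in J)$ of the torus
\[
T=\Bigl(\prod_{j\in J}R_{K(t_j^{1/N})/K}\Gm\times\Gm^{\mathcal R}\Bigr)\Big/\Gm^J,\qquad K=\Q(t_j:j\in J).
\]
Restriction to the generic fibre is an isomorphism on Chow groups. Indeed $\Gm^J$ acts by translations on the approximating varieties of $\mathcal Y$. A subvariety which does not dominate the base lies over the zero locus of a Laurent polynomial. Move it by a one-parameter subgroup on which the monomials of this polynomial have distinct weights. The limit is empty, so the subvariety is rationally equivalent to zero.

Hence $\rho$ is a subquotient of the Chow ring of $T$ over $\Qb(t_j:j\in J)$. The group $\Gamma$ acts trivially on the image of the base-change homomorphism, so $\rho$ occurs in the kernel.
\end{proof}

\end{document}
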